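\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{The Grid Minimizes Distinct Directions in $\mathbb{R}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $d\ge3$, a set of $n$ points in $\R^d$ with $o(n)$ points in each hyperplane determines at least $(2^{d-1}/\zeta(d)-o(1))n$ distinct directions. The constant is best possible and is attained by the integer grid. More generally, for $3\le k\le d$, the minimum over $d$-dimensional sets with $o(n)$ points in each $(k-1)$-flat is $(2^{k-1}/\zeta(k)+d-k+o(1))n$. We also prove that in a typical norm on $\R^d$, the minimum number of distinct distances among $n$ points with $o(n)$ in each hyperplane is $(2^{d-1}+o(1))n$.
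\end{abstract}

\section{Introduction}

For a finite point set $P$, let $N(P)$ be the number of distinct directions of the lines through two of its points. A classical theorem of Ungar \cite{Un} states that
\[
N(P)\ge 2\lfloor n/2\rfloor
\]
for every set $P$ of $n$ noncollinear points in the plane. This settled a problem of Scott \cite{Sc}, who also asked what happens in space. Pach, Pinchasi and Sharir \cite{PPS} proved that $n$ points spanning $\R^3$ determine at least $2n-O(1)$ directions, and found the exact minimum for odd $n$. For sets that affinely span $\R^d$, called \emph{$d$-dimensional} sets, the conjectured minimum is $(d-1)n-O(d^2)$; see \cite{BS,BMP}. Alon and Pinchasi \cite{AP} recently proved a lower bound of order $dn$.

The example behind this conjecture consists of $n-d+1$ collinear points and $d-1$ further points. It is $d$-dimensional only because of a few exceptional points. It is therefore natural to ask Scott's question for sets that are $d$-dimensional in a robust sense, with only a small fraction of their points in any hyperplane. For sumsets this distinction is fundamental: the doubling constant of a $d$-dimensional set can be about $d+1$, whereas by the Freiman--Bilu theorem it is at least about $2^d$ in the robust case \cite{Bi,GT}.

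The obvious candidate is the grid $\{1,\dots,m\}^d$, with $n=m^d$ points. Its directions correspond to the pairs $\pm v$ of primitive integer vectors in $(-m,m)^d$. There are $(c_d+o(1))n$ such pairs, where
\[
c_d=\frac{2^{d-1}}{\zeta(d)},\qquad\text{so that}\quad c_3=3.327\ldots,\quad c_4=7.391\ldots .
\]
Our main result is that no robustly $d$-dimensional set does asymptotically better.

\begin{theorem}\label{main}
For every $d\ge3$ and $\delta>0$ there is an $\varepsilon>0$ such that any set of $n$ points in $\R^d$ with at most $\varepsilon n$ points in each hyperplane determines at least
\[
\left(\frac{2^{d-1}}{\zeta(d)}-\delta\right)n
\]
distinct directions.
\end{theorem}

To our knowledge, the earlier bounds for such sets were those that hold for all $d$-dimensional sets, and these are only linear in $d$. The restriction $d\ge3$ is necessary, since a regular $n$-gon determines $n$ directions while $c_2=12/\pi^2>1$.

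We also determine the minimum when only flats of smaller dimension are required to contain few points.

\begin{theorem}\label{flats}
For all $3\le k\le d$ and $\delta>0$ there is an $\varepsilon>0$ such that any $d$-dimensional set of $n$ points in $\R^d$ with at most $\varepsilon n$ points in each $(k-1)$-flat determines at least $(c_k+d-k-\delta)n$ distinct directions.
\end{theorem}

The constant is again best possible: take a $k$-dimensional grid and $d-k$ further points, each of which adds at most $n$ directions.

The proof has two main parts. One is a sharp inequality of Brunn--Minkowski type for the directions of a dense subset of a box in $\Z^d$. The difficulty there is that a set with few differences need not have its fair share of primitive ones. The factor $\zeta(d)$ comes from a packing problem for intervals on a ray. The other part shows that few directions force additive structure. A \emph{box} in $\Z^r$ is a set $B=\{z\in\Z^r:|z_i|\le L_i\text{ for all }i\}$, where the \emph{sides} $L_i$ are positive integers. A \emph{progression} of rank $r$ and volume $|B|$ is a translate of $\varphi(B)$, where $\varphi:\Z^r\to\R^d$ is a homomorphism.

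\begin{theorem}\label{structure}
For all $d\ge3$ and $K,\delta>0$ there are $\varepsilon,C>0$ with the following property. If $n$ points in $\R^d$ determine at most $Kn$ directions, and at most $\varepsilon n$ of them lie in any plane, then all but at most $\delta n$ of them lie in a progression of rank at most $C$ and volume at most $Cn$.
\end{theorem}

The closest earlier work is that of Elekes \cite{El3}, who described planar sets with few directions when a positive fraction of the points are collinear. Like him, we use his theorem \cite{El1} on rich lines in Cartesian products.

Alon and Pinchasi \cite{AP} applied their bound to distinct distances in typical norms, and our method gives a sharp result for that problem too. A \emph{$d$-norm} is a norm on $\R^d$. The Hausdorff distance between unit balls makes the $d$-norms a Baire space, and a set of norms is \emph{meagre} if it is a countable union of nowhere dense sets. Alon, Buci\'c and Sauermann \cite{ABS} proved that outside a meagre set of norms, any $n$ points determine at least $(1-o(1))n$ distances. In \cite{AP} this is raised to order $dn$ for $d$-dimensional sets.

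\begin{theorem}\label{norms}
For every $d\ge3$ and $\delta>0$ there is an $\varepsilon>0$ such that the following holds for every $d$-norm outside a meagre set. Any set of $n$ points in $\R^d$ with at most $\varepsilon n$ points in each hyperplane determines at least $(2^{d-1}-\delta)n$ distinct distances.
\end{theorem}

The grid determines fewer than $2^{d-1}n$ distances in every norm, so this constant is also best possible.

Section 2 treats subsets of $\Z^d$. We prove Theorem \ref{structure} in Section 3, Theorems \ref{main} and \ref{flats} in Section 4, and Theorem \ref{norms} in Section 5. Section 6 contains some remarks and open problems.

We prove each theorem by considering a sequence of counterexamples with $\varepsilon\to0$, and hence $n\to\infty$. We suppress the index and pass to subsequences freely. The symbols $O,\Omega,\Theta,o$ refer to this sequence. Implied constants may depend on fixed parameters, but not on $n$.

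\section{Distinct directions in $\Z^d$}

For a box $B$ with sides $L_i$ and a positive integer $t$, let $tB$ be the box with sides $tL_i$. In this section we prove the following.

\begin{proposition}\label{lattice}
Let $d\ge2$. Let $B\subset\Z^d$ be a sequence of boxes all of whose sides tend to infinity, and let $A\subseteq B$. Then $N(A)\ge c_d|A|-o(|B|)$.
\end{proposition}

We need two lemmas. The first is a standard discrete form of the Brunn--Minkowski inequality, proved by compressions as in \cite{BL,GT}. For a finite set $X\subset\Z^d$, let $b(X)$ be the total number of axis-parallel lines that meet $X$.

\begin{lemma}\label{BM}
If $X,Y\subset\Z^d$ are finite and nonempty, and $b(X)<|X|$, then
\[
|X+Y|^{1/d}\ge(|X|-b(X))^{1/d}+|Y|^{1/d}.
\]
\end{lemma}

\begin{proof}
Translate both sets into the nonnegative orthant. To compress a set in direction $i$, replace its intersection with each line in that direction by the initial segment of the same size. This preserves $|X|$ and does not increase $b(X)$. Compressing both sets does not increase $|X+Y|$, because $|I+J|\ge|I|+|J|-1$ for nonempty $I,J\subset\Z$, with equality for intervals. After finitely many compressions, both sets are closed under decreasing coordinates within the orthant.

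Let $X_0$ be the set of nonnegative vectors $x$ with $x+(1,\dots,1)\in X$. Then $|X_0|\ge|X|-b(X)$ and $X_0+\{0,1\}^d\subseteq X$. Now apply the Brunn--Minkowski inequality to $X_0+[0,1]^d$ and $Y+[0,1]^d$, whose sum has volume $|X_0+\{0,1\}^d+Y|\le|X+Y|$.
\end{proof}

The second lemma is the source of the zeta function.

\begin{lemma}\label{ray}
Let $d\ge2$, $\rho\ge0$, $r_0>0$, and $0\le r_t\le r_0$ for $t=1,2,\dots$. Suppose that $r_s+r_t\le\rho(t-s)$ whenever $0\le s<t$ and $r_s,r_t>0$. Then
\[
\sum_{t\ge1}\left(\frac{r_t}{t}\right)^d\le\zeta(d)\left(\frac\rho2\right)^d .
\]
\end{lemma}

\begin{proof}
Consider the indices $t\ge1$ with $r_t>0$. The intervals $I_t=[\rho t-r_t,\rho t+r_t]$ have disjoint interiors, lie in $[r_0,\infty)$, and have length at most $2r_0$. Put
\[
a_t=\int_{I_t}\frac{dx}{x},\qquad\text{so that}\qquad \frac{r_t}{t}=\rho\tanh\frac{a_t}{2}.
\]
Since $1/x$ is decreasing, the sum of any $m$ of the numbers $a_t$ is at most
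\[
\int_{r_0}^{(2m+1)r_0}\frac{dx}{x}=\ell_1+\dots+\ell_m,\qquad\text{where}\quad \ell_i=\log\frac{2i+1}{2i-1}.
\]
The function $h(a)=\tanh^d(a/2)$ is increasing and convex on $[0,\log3]$. Indeed, with $\tau=\tanh(a/2)\in[0,\frac12]$ we have $h'(a)=\frac d2\tau^{d-1}(1-\tau^2)$, which increases as long as $\tau^2\le\frac{d-1}{d+1}$. The majorization inequality for increasing convex functions, applied to each finite collection of the $a_t$, now gives
\[
\sum_t h(a_t)\le\sum_{i\ge1}h(\ell_i)=\sum_{i\ge1}(2i)^{-d}=2^{-d}\zeta(d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{lattice}]
It suffices to show that every subsequence has a further subsequence on which the inequality holds.

We keep track of all congruence conditions at once. Let $G=\widehat\Z^d$ be the inverse limit of the groups $(\Z/q\Z)^d$, with its Haar probability measure. Let $G^*$ be the set of $v\in G$ that lie in $pG$ for no prime $p$. It has measure $1/\zeta(d)$. Multiplication by a positive integer $t$ is injective on $G$ and multiplies measures by $t^{-d}$. The sets $tG^*$ are disjoint and their measures add up to $1$. Hence, for every bounded measurable $f$ and every $x\in G$,
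\begin{equation}\label{polar}
\int_G f=\int_{G^*}\sum_{t\ge1}\frac{f(x+tv)}{t^d}\,dv .
\end{equation}

Let $V\subseteq2B$ be the set of primitive vectors that have a nonzero multiple in $A-A$, so that $|V|=2N(A)$. Along a subsequence, $|A\cap C|/|B|$ and $|V\cap C|/|B|$ converge for every congruence class $C=x+qG$. Both limits are at most $2^dq^{-d}$. They therefore define measures on $G$ with bounded densities, which we call $f$ and $g$, respectively. We have to prove that
\begin{equation}\label{goal}
\int f\le 2^{-d}\zeta(d)\int g .
\end{equation}

\begin{claim}\label{local}
For each integer $j\ge1$ and almost every $(x,v)\in G\times G^*$, if $f(x)>0$ and $f(x+jv)>0$, then
\[
f(x)^{1/d}+f(x+jv)^{1/d}\le j\,g(v)^{1/d}.
\]
\end{claim}

To prove the claim, write $f_q(x)$ for the average of $f$ over $x+qG$, and define $g_q$ similarly. Fix $q$, and put
\[
X=A\cap(x+jv+jqG),\qquad Y=A\cap(x+jqG).
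\]
Suppose that $f_{jq}(x)$ and $f_{jq}(x+jv)$ are positive. Since $b(X)=o(|B|)$, Lemma \ref{BM} gives
\[
\frac{|X-Y|}{|B|}\ge(jq)^{-d}\left(f_{jq}(x)^{1/d}+f_{jq}(x+jv)^{1/d}\right)^d-o(1).
\]
The set $\frac1j(X-Y)$ lies in $2B\cap(v+qG)$, and its primitive elements belong to $V$.

No vector in $v+qG$ is divisible by a prime that divides $q$. Thus the number of nonprimitive vectors in $2B\cap(v+qG)$ is at most
\[
\Big(2^dq^{-d}\sum_{p\nmid q}p^{-d}+o(1)\Big)|B|.
\]
Here we use the Chinese remainder theorem for the primes up to a large constant. For the remaining primes, note that only $o(|B|)$ vectors of $2B$ have a zero coordinate, and at most $|2B|/p^d$ of the others are divisible by $p$. It follows that
\[
g_q(v)\ge j^{-d}\left(f_{jq}(x)^{1/d}+f_{jq}(x+jv)^{1/d}\right)^d-2^d\sum_{p\nmid q}p^{-d}.
\]
Take $q=m!$ and let $m\to\infty$. By the martingale convergence theorem, $f_{jq}\to f$ and $g_q\to g$ almost everywhere. This proves the claim.

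We may assume that the essential supremum $M$ of $f$ is positive, and that $f\le M$ everywhere. Fix $0<\eta<1$. The maps $(x,v)\mapsto(x+sv,v)$ preserve measure. So, by Fubini's theorem, there is an $x$ with $f(x)\ge(1-\eta)M$ such that, for almost every $v\in G^*$, the assertion of Claim \ref{local} holds at $(x+sv,v)$ for all integers $s\ge0$ and $j\ge1$. For such $v$, the numbers
\[
r_t=\min\{f(x+tv),f(x)\}^{1/d},\qquad \rho=g(v)^{1/d}
\]
satisfy the hypotheses of Lemma \ref{ray}. Since $r_t^d\ge(1-\eta)f(x+tv)$, we get
\[
(1-\eta)\sum_{t\ge1}\frac{f(x+tv)}{t^d}\le2^{-d}\zeta(d)\,g(v).
\]
Integrating over $G^*$, using (\ref{polar}), and letting $\eta\to0$ proves (\ref{goal}).
\end{proof}

\section{Sets with few directions}

In this section we prove Theorem \ref{structure}, using three known results.

The first is the Szemer\'edi--Trotter theorem \cite{ST}: a set of at most $m$ points in a real affine or projective space has $O(m^2/T^3+m/T)$ lines with at least $T\ge2$ points. Summing over dyadic ranges, the number of pairs of points whose line contains between $T$ and $M$ points of the set is
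\begin{equation}\label{ST}
O(m^2/T+mM).
\end{equation}

\begin{theorem}[Elekes \cite{El1}]\label{elekes}
For every $\gamma>0$ there is a $\gamma'>0$ with the following property. Let $I,J\subset\R$ have at most $m$ elements each. If each of at least $\gamma m$ lines contains at least $\gamma m$ points of $I\times J$, then at least $\gamma'm$ of these lines are parallel or concurrent.
\end{theorem}

The next statement collects the Balog--Szemer\'edi theorem, Freiman's theorem, and the usual rank reduction in torsion-free groups; see \cite[Chapters 2, 3 and 5]{TV} and \cite{Bi}.

\begin{theorem}\label{freiman}
Let $X\subset\R^d$ be finite.
\begin{enumerate}
\item[(a)] If $x_1-x_2=x_3-x_4$ has at least $\gamma|X|^3$ solutions in $X$, then some $X'\subseteq X$ satisfies $|X'|\ge|X|/C$ and $|X'+X'|\le C|X|$, where $C=C(\gamma)$.
\item[(b)] If $|X+X|\le K|X|$, then $X$ lies in a progression of rank at most $C$ and volume at most $C|X|$, where $C=C(K)$.
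\item[(c)] If a homomorphism $\varphi:\Z^r\to\R^d$ is not injective on the box $tB$, then $\varphi(B)$ lies in a progression of rank less than $r$ and volume at most $C|B|$, where $C=C(r,t)$.
\end{enumerate}
\end{theorem}

The geometric idea is as follows. The three side directions of a triangle are collinear at infinity. When few points are coplanar, two typical directions leave only boundedly many choices for the third, and so almost determine the shape of the triangle.

\begin{lemma}\label{triangles}
Let $P\subset\R^d$ have $n$ points, with $N(P)=O(n)$. Let $X,Y\subseteq P$ have size $\Omega(n)$, and suppose that each plane contains $o(n)$ points of $X$. Then there is a set $W$ of $O(n)$ vectors such that $x-y\in W$ for $\Omega(n^2)$ pairs $(x,y)\in X\times Y$.
\end{lemma}

\begin{proof}
Let $D$ be the set of directions of $P$, viewed as points of the projective space at infinity. For $y\in Y$, let $D_y\subseteq D$ consist of the directions from $y$ to the points of $X\setminus\{y\}$. For each $u\in D_y$ choose one such point $x(y,u)$.

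Let $T$ be a large constant. By (\ref{ST}), only $O(n^2/T)$ pairs lie on lines with between $T$ and $n/T$ points of $P$. There are $O(T)$ lines with more points, and each carries $o(n^2)$ pairs of $X\times Y$. Thus $\Omega(n^2)$ pairs of $X\times Y$ lie on lines with fewer than $T$ points. After shrinking $Y$ by a constant factor, we may assume that $|D_y|=\Omega(n)$ for all $y\in Y$.

We repeat this count at infinity, with another large constant $T'$. Call a pair of distinct directions \emph{poor} if their line contains fewer than $T'$ points of $D$. Only $O(n^2/T')$ pairs lie on lines with between $T'$ and $n/T'$ points of $D$, and there are $O(T')$ lines with more points. Every line at infinity contains $o(n)$ points of $D_y$, because the corresponding points $x(y,u)$ are coplanar. Hence each $D_y$ contains $\Omega(n^2)$ poor pairs. As $|D|=O(n)$, there is a direction $u_0$ for which $\Omega(n^2)$ pairs $(y,u)$ have $u_0,u\in D_y$ with $\{u_0,u\}$ poor.

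For such a pair $(y,u)$, the direction $u'$ of $x(y,u)-x(y,u_0)$ is a third point of $D$ on the line through $u_0$ and $u$. Given $u$, there are fewer than $T'$ possibilities for $u'$. Keeping only the most frequent one, we retain $\Omega(n^2)$ pairs, and $u'$ now depends only on $u$.

Fix a nonzero vector $w_0$ of direction $u_0$. Let $w(u)$ be the unique vector of direction $u$ for which $w(u)-w_0$ has direction $u'$, and let $W_0$ be the set of these $O(n)$ vectors. Define $\alpha_y\ne0$ by $x(y,u_0)=y+\alpha_yw_0$. For every retained pair we then have $x(y,u)=y+\alpha_yw(u)$. So, after shrinking $Y$ by another constant factor, every $y\in Y$ satisfies
\begin{equation}\label{rich}
y+\alpha_yw\in X\qquad\text{for $\Omega(n)$ vectors $w\in W_0$.}
\end{equation}

Let $\xi$ be a generic linear functional on $\R^d$. The graphs of the functions $t\mapsto\alpha_yt+\xi(y)$ are $\Omega(n)$ distinct lines, each containing $\Omega(n)$ points of $\xi(W_0)\times\xi(X)$. By Theorem \ref{elekes}, $\Omega(n)$ of them are parallel or concurrent. If they are parallel, with slope $\alpha$, then $W=\alpha W_0$ is as required.

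Suppose that they are concurrent. Then their slopes $\alpha_y$ are distinct, and the points $(\alpha_y,\xi(y))$ are collinear. Since $\xi$ is generic, the points $(\alpha_y,y)\in\R^{d+1}$ are collinear too, so $y=y_0-\alpha_yz$ for fixed $y_0,z$. Some $w\ne z$ occurs in (\ref{rich}) for $\Omega(n)$ of these $y$. The points $y_0+\alpha_y(w-z)$ are then $\Omega(n)$ distinct collinear points of $X$, a contradiction.
\end{proof}

\begin{corollary}\label{cover}
Let $P$ and $X$ be as in Lemma \ref{triangles}, and fix $\delta>0$. Then $O(1)$ translates of $X$ cover all but at most $\delta n$ points of $P$.
\end{corollary}

\begin{proof}
By the lemma, any $Y\subseteq P$ with $|Y|\ge\delta n$ has $\Omega(n)$ points in one translate $X-w$. The constant is uniform in $Y$, as we may take the worst $Y$ for each $n$. Apply this repeatedly to the set of uncovered points.
\end{proof}

Theorem \ref{structure} follows from the next proposition, applied to a sequence of counterexamples with $\varepsilon\to0$ and $C\to\infty$.

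\begin{proposition}\label{model}
Let $P\subset\R^d$ have $n$ points, with $N(P)=O(n)$ and $o(n)$ points in each plane. Fix $0<\delta<1$. After passing to a subsequence and translating $P$, there are a fixed $r$, boxes $B\subset\Z^r$, sets $A\subseteq B$ and homomorphisms $\varphi:\Z^r\to\R^d$ with
\[
|B|=O(n),\qquad |A|\ge(1-\delta)n,\qquad \varphi(A)\subseteq P,
\]
such that for every fixed $t$:
\begin{enumerate}
\item[(i)] $\varphi$ is injective on $tB$ for all large $n$;
\item[(ii)] each plane contains $o(n)$ points of $\varphi(tB)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{triangles} with $X=Y=P$. By the Cauchy--Schwarz inequality and Theorem \ref{freiman}(a), some $X'\subseteq P$ has $|X'|=\Omega(n)$ and $|X'+X'|=O(n)$. By Corollary \ref{cover}, $O(1)$ translates of $X'$ cover a set $P_0\subseteq P$ of at least $(1-\delta)n$ points. Then $|P_0+P_0|=O(n)$, so $P_0$ lies in a progression of bounded rank and volume $O(n)$. Choose the least rank $r$ for which this holds along some subsequence, and let $A=B\cap\varphi^{-1}(P_0)$. Theorem \ref{freiman}(c) gives (i).

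For (ii), let $S\subseteq tB$ be mapped into a plane $\Pi$. The number $m$ of translates of $\Pi$ that meet $P_0$ tends to infinity, uniformly in $\Pi$. Choose one $a\in A$ over each of them. The $m$ sets $a+S$ are disjoint subsets of $(t+1)B$, so $|S|=O(n/m)=o(n)$.
\end{proof}

\section{Distinct directions in $\R^d$}

We first prove Theorem \ref{main}, by induction on $d\ge3$. Consider a sequence of sets $P$ with $N(P)=O(n)$ and $o(n)$ points in each hyperplane. Fix $\delta$, and take $A,B,\varphi$ from Proposition \ref{model}. Since $\delta$ is arbitrary, it is enough to prove that, along a subsequence,
\begin{equation}\label{want}
N(P)\ge c_d|A|-o(n).
\end{equation}

Order the sides of $B$ so that $L_1\ge\dots\ge L_r$. The set $\varphi(B)$ is covered by $\prod_{i\ge d}(2L_i+1)$ hyperplanes. Hence $r\ge d$ and $L_d\to\infty$. Put $M_{d+1}=2L_1+1$ and $M_{i+1}=(2L_i+1)M_i$ for $d<i<r$. The linear map
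\[
z\longmapsto\Big(z_1+\sum_{i>d}M_iz_i,\ z_2,\dots,z_d\Big)
\]
takes $B$ bijectively onto a box in $\Z^d$ whose sides tend to infinity. A linear map cannot increase the number of directions or of differences. So Proposition \ref{lattice} and Lemma \ref{BM} give
\begin{equation}\label{abstract}
N(A)\ge c_d|A|-o(n),\qquad |A-A|\ge2^d|A|-o(n).
\end{equation}

This does not yet prove (\ref{want}), because $\varphi$ may identify directions. That happens, for instance, for grids over $\Z[\sqrt2]$. Let $U$ be the set of $u\in2B$ for which there is a $u'\in2B$ such that $u,u'$ are linearly independent but $\varphi(u),\varphi(u')$ are parallel. Then
\[
N(P)\ge N(A)-|U|,
\]
and we are done if $|U|=o(n)$. We may therefore assume that $|U|=\Omega(n)$. We will show that in this case $P$ has even more directions.

Write $L=L_1$, $e=(1,0,\dots,0)\in\Z^r$ and $\|z\|_B=\max_i|z_i|/L_i$. Let $\pi:\R^d\to\R^{d-1}$ be a linear map with kernel $\R\varphi(e)$, and put $\theta=\pi\circ\varphi$.

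\begin{claim}\label{second}
There is an $e'\in\Z^r$, linearly independent of $e$, with $\theta(e')=0$ and $\|e'\|_B=O(1/L)$.
\end{claim}

\begin{proof}
Let $X=\theta(2B)$ and $X'=\theta(4B)$, and let $F$ be the number of $z\in4B$ with $\theta(z)=0$. Each point of $X$ has at most $F$ preimages in $2B$, and each point of $X'$ has at least $F$ preimages in $8B$. Hence $|X|$ and $|X'|$ are $\Theta(n/F)$. By Proposition \ref{model}(ii), $F=o(n)$ and each line contains $o(n/F)$ points of $X'$.

Call $x\in X\setminus\{0\}$ \emph{rich} if $\R x$ contains at least $T$ points of $X$. If $x$ is rich and $y\in X$, then the line through $y$ and $y+x$ contains at least $T$ points of $X'$. By (\ref{ST}), the number of rich points is at most $(O(1/T)+o(1))n/F$. So, for a large constant $T$, there are $\Omega(n)$ vectors $u\in U$ for which $\theta(u)$ is neither zero nor rich. Some line parallel to $e$ contains $\Omega(L)$ of them.

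On this line $\theta(u)=x$ is constant. For each of these $u$ choose a partner $u'$, and write $\varphi(u')=\lambda\varphi(u)$. Then $\lambda x=\theta(u')\in X$, so $\lambda$ takes fewer than $T$ values. We obtain a single $\lambda$, a set $J\subseteq[-2L,2L]$ of $\Omega(L)$ integers, and linearly independent pairs $u_j,u_j'\in2B$ with
\[
u_j=u_0+je,\qquad\varphi(u_j')=\lambda\varphi(u_j)\qquad(j\in J).
\]

If $1\le H=o(L)$, then any set of $\Omega(L)$ integers in $[-2L,2L]$ has two elements whose difference is at least $H$ and is $O(H)$. Indeed, a maximal $H$-separated subset has $\Omega(L/H)$ elements, and we can take its closest pair. In particular, two elements of $J$ differ by a positive integer $m=O(1)$. Let $e'$ be the difference of the corresponding vectors $u_j'$, so that
\[
\varphi(e')=\lambda m\varphi(e),\qquad 0<\|e'\|_B\le4 .
\]

Suppose that $L\|e'\|_B\to\infty$ along a subsequence. Apply the observation above, with $H=5m/\|e'\|_B$, to the largest residue class of $J$ modulo $m$. It gives $i,j\in J$ and an integer $h$ with $j-i=hm$ and $5\le\|he'\|_B=O(1)$. But $\varphi(he')=\varphi(u_j'-u_i')$ and $\|u_j'-u_i'\|_B\le4$, contradicting Proposition \ref{model}(i). Thus $\|e'\|_B=O(1/L)$.

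Finally, suppose that $e'=ae$. Then $a$ is a bounded integer and $\lambda=a/m$, so $\varphi(mu_j')=\varphi(au_j)$. Proposition \ref{model}(i) gives $mu_j'=au_j$, contradicting the independence of $u_j$ and $u_j'$.
\end{proof}

\begin{claim}\label{fibres}
If $|U|=\Omega(n)$, then $N(P)\ge2^{d-1}|A|-o(n)$.
\end{claim}

\begin{proof}
Split $A$ into the fibres $A_y=A\cap\theta^{-1}(y)$, and let $M$ be the size of a largest one. Adding a largest fibre to one point from each fibre gives disjoint subsets of $2B$. So there are $O(n/M)$ nonempty fibres.

Let $b_y$ be the number of lines parallel to $e$ or $e'$ that meet $A_y$. Each such line meets only one fibre and contains $\Omega(L)$ points of $2B$. Hence $\sum_yb_y=o(n)$. Fix $0<\eta<1$ and discard the fibres with $b_y>\eta|A_y|$. This discards $o(n)$ points.

A generic linear map $\Q^r\to\Q^2$ taking $e,e'$ to the standard basis is injective on $A$. Clearing denominators and applying Lemma \ref{BM} in $\Z^2$, we see that any two remaining fibres satisfy
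\[
|A_x-A_y|\ge4(1-\eta)\min\{|A_x|,|A_y|\}.
\]
For $x\ne y$, the vectors of $\varphi(A_x-A_y)$ all project to $x-y\ne0$, and hence have distinct directions. Pairs $x,y$ with different directions in $\R^{d-1}$ give disjoint sets of directions in $\R^d$. Choosing the best pair in each direction, we obtain
\begin{equation}\label{levels}
N(P)\ge4(1-\eta)\sum_{t=1}^{M}N(Y_t),
\end{equation}
where $Y_t$ is the set of remaining $y$ with $|A_y|\ge t$.

We have $\sum_t|Y_t|=|A|-o(n)$. The values of $t$ with $t<\eta M$ or $|Y_t|<\eta n/M$ contribute $O(\eta n)$ to this sum. For any other $t$, a hyperplane of $\R^{d-1}$ with $s$ points of $Y_t$ lifts to a hyperplane with at least $s\eta M$ points of $P$. Thus $s=o(|Y_t|)$, uniformly in $t$. It follows that $N(Y_t)\ge(2^{d-3}-o(1))|Y_t|$. For $d=3$ this is Ungar's theorem, and for $d\ge4$ it follows from the induction hypothesis, since $c_{d-1}\ge2^{d-3}$. Substituting in (\ref{levels}) and letting $\eta\to0$ proves the claim.
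\end{proof}

As $2^{d-1}>c_d$, inequality (\ref{want}) holds in both cases. This completes the proof of Theorem \ref{main}.

\medskip

To deduce Theorem \ref{flats} we use the following consequence of Ungar's theorem.

\begin{lemma}\label{project}
Let $p,q$ be distinct points of a finite set $P\subset\R^d$, and let $P'$ be the projection of $P$ along $q-p$. Then $N(P)\ge N(P')+|P'|$.
\end{lemma}

\begin{proof}
Let $u$ be the direction of $q-p$. The other directions of $P$ project onto the set of directions of $P'$. Consider a line $\ell$ through the image of $p$ that contains $s\ge1$ other points of $P'$. Let $S$ consist of $p,q$ and one preimage of each of these $s$ points. It is a noncollinear planar set, in which only the pair $p,q$ has direction $u$.

We have $N(S)\ge|S|$. This is clear if $|S|=3$, and is Ungar's theorem if $|S|$ is even. Otherwise, deleting a suitable one of $p,q$ leaves a noncollinear set of even size, which determines at least $|S|-1$ directions other than $u$.

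So at least $s+1$ directions of $P$ project to the direction of $\ell$. The numbers $s$ add up to $|P'|-1$ over all $\ell$. Counting $u$ as well, we get $N(P)\ge N(P')+(|P'|-1)+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flats}]
We use induction on $d-k$. The case $k=d$ is Theorem \ref{main}. Let $k<d$ and consider a sequence of counterexamples. If each $k$-flat contains $o(n)$ points of $P$, apply the induction hypothesis for $k+1$, noting that $c_{k+1}\ge2c_k\ge c_k+1$.

Otherwise we may assume that some $k$-flat $\Pi$ contains $\Omega(n)$ points. Since $k\ge3$, Corollary \ref{cover} applies to $X=P\cap\Pi$. Thus, for each fixed $\eta>0$, all but at most $\eta n$ points of $P$ lie on $O(1)$ translates of $\Pi$. Let $h$ be a nonzero linear functional that is constant on $\Pi$. It takes $o(n)$ values on $P$, and it takes at least two because $P$ is $d$-dimensional.

Let $\xi$ be a linear functional that is injective on $P$. Among the pairs $p,q\in P$ with $h(q)>h(p)$, choose one that maximizes $\xi(q-p)/h(q-p)$. In every maximizing pair, the upper point maximizes $\xi$ among the points of $P$ with its value of $h$. Every pair parallel to $q-p$ is maximizing. Hence the projection $P'$ along $q-p$ loses at most one point for each value of $h$, and $|P'|=n-o(n)$.

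The set $P'$ is $(d-1)$-dimensional. A $(k-1)$-flat of $\R^{d-1}$ lifts to a $k$-flat on which $h$ is not constant. This flat meets each translate of $\Pi$ in dimension at most $k-1$, and so contains $o(n)$ points of $P$. The induction hypothesis therefore applies to $P'$, and Lemma \ref{project} gives
\[
N(P)\ge(c_k+d-1-k)n+n-o(n).\qedhere
\]
\end{proof}

\section{Distinct distances in typical norms}

In this section we prove Theorem \ref{norms}. We need only one property of typical norms. Its proof follows the method of Alon, Buci\'c and Sauermann \cite{ABS}, which uses polytopes with small generic facets.

\begin{lemma}\label{generic}
The following holds for every $d$-norm outside a meagre set. If $v_1,\dots,v_s$ are pairwise nonparallel nonzero vectors whose span over $\Q$ has dimension $r$, then the span over $\Q$ of the numbers $\|v_i\|$ has dimension at least $s-dr$.
\end{lemma}

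\begin{proof}
In a violation we can write $v_i=\sum_{j\le r}a_{ij}x_j$ and $\|v_i\|=\sum_{j\le m}b_{ij}y_j$, with rational coefficients, $x_j\in\R^d$, $y_j\in\R$ and $dr+m<s$. Fix $r,m,s$, the coefficients, and a positive integer $T$. Let $\mathcal F$ be the set of norms that have such a violation in which all coordinates of the $x_j,y_j$ lie in $[-T,T]$, the $v_i$ have Euclidean length at least $1/T$, and the angles between the lines $\R v_i$ are at least $1/T$. By compactness, $\mathcal F$ is closed. There are countably many such sets, so it suffices to show that the complement of $\mathcal F$ is dense.

Approximate a given unit ball by a strictly convex one, and approximate that by a polytope
\[
\{z:|\langle w_l,z\rangle|\le t_l\text{ for all }l\},
\]
with $w_l\in\Q^d$ and with the $t_l$ algebraically independent over $\Q$. If the second approximation is close enough, each face subtends an angle less than $1/T$ at the origin. Suppose that this polytope defines a norm in $\mathcal F$. Each $v_i$ satisfies $|\langle w_l,v_i\rangle|=t_l\|v_i\|$ for some $l$, and different indices $i$ give different indices $l$. Then $s$ of the $t_l$ lie in the field generated by the $dr+m<s$ coordinates of the $x_j,y_j$, which is impossible.
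\end{proof}

\begin{proof}[Proof of Theorem \ref{norms}]
Consider a sequence of counterexamples $P$, for norms that satisfy Lemma \ref{generic}. Apply the lemma to one difference vector from each direction of $P$. These vectors span a space of dimension less than $n$ over $\Q$, so $P$ determines at least $N(P)-dn$ distances. Hence $N(P)=O(n)$.

Take $A$, $B\subset\Z^r$ and $\varphi$ from Proposition \ref{model}, and let $Z=\varphi(A-A)\setminus\{0\}$. By (\ref{abstract}), $|Z|\ge2^d|A|-o(n)$. Choose a maximal family of pairs of vectors in $Z$ such that the two vectors in each pair have equal norms, and no two vectors in the whole family are parallel. If there are $m$ pairs, Lemma \ref{generic} gives $m\ge2m-dr$, so $m=O(1)$.

Delete from $Z$ all vectors parallel to one of these $2m$ vectors. By Proposition \ref{model}(ii), this deletes $o(n)$ vectors. By maximality, two remaining vectors of equal norm are parallel, and hence equal up to sign. So $P$ determines at least $2^{d-1}|A|-o(n)$ distances. Since $|A|/n$ can be taken arbitrarily close to $1$, the theorem follows.
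\end{proof}

\section{Concluding remarks and open problems}

\begin{itemize}
\item Theorem \ref{flats} has a covering form, in the style of the Freiman--Bilu theorem. If a $d$-dimensional set determines at most $(c_k+d-k-\delta)n$ directions, then all but at most $\delta n$ of its points lie on $C(d,\delta)$ flats of dimension $k-1$. Indeed, suppose that removing $C\to\infty$ flats greedily leaves a set $X$ of more than $\delta n$ points. Each $(k-1)$-flat contains at most $n/C$ points of $X$. By Corollary \ref{cover} it contains $o(n)$ points of $P$, contradicting Theorem \ref{flats}.

In particular, a $d$-dimensional set with at most $(d+0.32)n$ directions has all but an arbitrarily small fraction of its points on boundedly many planes. Our theorems do not cover such sets, and so do not settle the conjectured bound $(d-1)n-O(d^2)$ for all $d$-dimensional sets.

\item Proposition \ref{lattice} holds for $d=2$, but the proof of Lemma \ref{triangles} needs $d\ge3$. In the plane, Elekes conjectured that few directions force many points onto a conic; see \cite{El3}. This suggests a planar form of Theorem \ref{main}: does every set of $n$ points with $o(n)$ on each conic determine at least $(12/\pi^2-o(1))n$ directions?

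\item The lattice points in a large dilate of any centrally symmetric convex body attain the bound of Theorem \ref{main}. We expect that these are essentially the only extremal sets, up to affine maps and changes of $o(n)$ points. It would also be interesting to find an explicit dependence of $\varepsilon$ on $\delta$.
\end{itemize}

\end{document}
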